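\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cF}{\mathcal F}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\cH}{\mathcal H}
\newcommand{\ii}{\mathrm i}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\DeclareMathOperator*{\ave}{Ave}
\DeclareMathOperator{\cas}{cas}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Oracle bounds and minimax rates for tomography\\ from unknown viewing directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
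\maketitle

\begin{abstract}
We determine the minimax rate for recovering an object in dimension
$d\in\{2,3\}$ from $n$ noisy projections whose orientations are not observed.
This is the basic model of single-particle cryo-electron microscopy. The object
has Sobolev smoothness $\beta>1$ and generic low-order moments, and the
orientations follow an unknown distribution. At every noise level
$\sigma\ge n^{-1/2}$, the minimax mean squared error is of exact order
$k^{-2\beta}$, where $k\ge1$ solves $k^{2\beta+d+1}(1+\sigma^2k)^k=n/\sigma^2$
(and $k=1$ if there is no such solution). Up to the noise level
$n^{-1/(2\beta+d-1)}$, this is the rate of an oracle that knows the
orientations. Beyond that level, more images help only logarithmically, and for
fixed $\sigma$ the rate is $(\log\log n/\log n)^{2\beta}$. The optimal
estimator is a relative of non-local means: it situates each image through a few
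weighted means and then performs a debiased polynomial regression.
\end{abstract}

\section{Introduction}

In classical tomography the direction of every projection is known, and optimal
rates of reconstruction have long been available \cite{JS,KT}. In
single-particle cryo-electron microscopy (cryo-EM), each image shows a copy of a
molecule in a random orientation that nobody records \cite{BBS}. The object then
has to be recovered from a large number of noisy, unlabeled views. The question
we address is how accurately this can be done, as a function of the number of
views and of the noise level, when the object is not described by a fixed number
of parameters.

Without noise, the moments of the projections determine their orientations
under generic conditions. This goes back to Goncharov \cite{Gon} and, in the
plane, to Basu and Bresler \cite{BB1}, who also studied the effect of noise on
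the angle estimates \cite{BB2}. Other methods order the projections by comparing
them with each other \cite{CSSS,SW}. Panaretos \cite{Pan} gave a consistent
estimator for objects that admit a mixture representation. A different line of
work, started by Kam \cite{Kam}, avoids the orientations and uses moments of the
distribution of the images. It has led to a detailed theory for generic objects
in a space of fixed dimension, where a sample size polynomial in $\sigma$
suffices \cite{BBK,FLS,SKK}. To our knowledge, no minimax rate over a smoothness
class has been established for this model.

More is known for the simpler problem of randomly shifted curves, also called
multi-reference alignment, which involves no projection. For band-limited
signals, Bandeira, Niles-Weed and Rigollet \cite{BNR} showed that the worst-case
sample size is a power of $\sigma$ whose exponent grows linearly with the band
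limit. Dou, Fan and Zhou \cite{DFZ} obtained rates in growing dimension when the
Fourier coefficients are bounded below in modulus. For Sobolev signals and fixed
noise, Bontemps and Gadat \cite{BG} proved upper and lower bounds that are
different powers of $\log n$.

Our starting point is the analysis of non-local means (NLM) by Arias-Castro,
Salmon and Willett \cite{ASW}. They showed that comparing image patches through
their \emph{means} is enough to imitate an oracle that knows which observations
belong together. Polynomial regression then removes the bias caused by the
irregular design, and the risk has an elbow at the noise level where the
imitation stops being perfect. We carry this program over to tomography, with
whole projections in the role of patches.

\subsection{Our contribution}

We find the minimax mean squared error up to a constant factor, in dimensions
two and three and for all $\sigma\ge n^{-1/2}$ (Theorem~\ref{thm:main}). With
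known orientations, resolving frequencies up to $k$ incurs a variance of order
$\sigma^2k^{d+1}/n$. We show that not knowing them multiplies this variance by
$(1+\sigma^2k)^{k}$, up to a constant in the exponent, and that no estimator
avoids this factor. The upper bound needs no knowledge of the distribution of
the orientations and no smoothness of its density. The lower bound holds even
when that distribution is known to be uniform.

Three ingredients are added to the program of \cite{ASW}. First, for a generic
object the orientation is a \emph{polynomial} function of finitely many weighted
means of the projection. Second, this polynomial can be learned from unlabeled
images at the parametric rate. Third, because it is a polynomial, the bias
caused by noise in the means can be removed exactly, so the method keeps working
past the elbow. For the last step we borrow the complex-variable correction of
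Stefanski \cite{Ste,NS}. The resulting estimator is akin to those of regression
with errors in variables \cite{FT,DFC}.

\subsection{Organization of the paper}

Section~\ref{sec:setting} sets up the model and Section~\ref{sec:method}
constructs the estimator. The risk bounds are stated in
Section~\ref{sec:results}, and their scope is discussed in
Section~\ref{sec:discussion}. All proofs are in Section~\ref{sec:proofs}.

\subsection{Notation}

We write $|\cdot|$ for Euclidean norms, and $\|\cdot\|$ for the $L^2$ norm of a
function or the operator norm of a matrix. Spheres carry their uniform
probability measure, $S=S^{d-1}$, and $\ave$ denotes an average. A \emph{form}
is a homogeneous polynomial on $\R^d$. The products $a\cdot x$ and
$\langle\cdot,\cdot\rangle$ are extended to complex arguments bilinearly, and
$\ii=\sqrt{-1}$. The constants $c,C$, and those implicit in $\preceq$, $\asymp$
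and $O(\cdot)$, depend only on the parameters $d,\beta,C_0$ introduced below.

\section{Object estimation from unoriented projections}\label{sec:setting}

Let $d\in\{2,3\}$ and let $f:\R^d\to\R$ be supported in the unit ball. An
\emph{orientation} is a $d\times(d-1)$ matrix $U$ with orthonormal columns. With
$\nu$ a unit normal to its range, the associated projection is
\[
P_Uf(y)=\int_\R f(Uy+t\nu)\,dt,\qquad y\in\R^{d-1}.
\]
We observe
\begin{equation}\label{model}
Y_i=P_{U_i}f+\sigma W_i,\qquad i=1,\dots,n,
\end{equation}
where the $W_i$ are independent standard white noises on the unit ball of
$\R^{d-1}$ and $\sigma$ is known. The $U_i$ are unobserved, i.i.d., and
independent of the noise. They have an unknown density $\pi$ with respect to the
$O(d)$-invariant probability measure, with $1/C_0\le\pi\le C_0$. The data
determine $f$ at best up to an orthogonal transformation, so we use the loss
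\[
D(\wh f,f)^2=\min_{Q\in O(d)}\|\wh f-f\circ Q\|^2 .
\]

Orientations can only be told apart if the object looks different from different
sides. We express this through its low-order moments. Fix $J=d^2+d+1$ and
$N=451$, and define the forms
\[
m_j(u)=\int (x\cdot u)^jf(x)\,dx,\qquad m=m^f=(m_2,\dots,m_J).
\]
Give the variable $z_j$ the weight $j$, and let $\mathcal W$ be the space of
polynomials in $z=(z_2,\dots,z_J)$ whose monomials all have weight $N$. The
linear map $T_m:A\mapsto A\circ m$ sends $\mathcal W$ into the forms of degree
$N$. Equip $\mathcal W$ with the Euclidean norm of the coefficients and the
forms with the norm of $L^2(S)$. Let
$\varsigma(m)=\min_{\|F\|=1}|T_m^*F|$. This is a continuous function of $m$, and
it is positive exactly when $T_m$ is onto.

\begin{dfn}[Object class]
$\cF(\beta,C_0)$ is the set of $f$ supported in the unit ball with
$\|f\|_{H^\beta}\le C_0$ and $\varsigma(m^f)\ge1/C_0$.
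\end{dfn}

The second condition is generic. It does not involve $m_1$, so centered objects
are allowed.

\begin{lem}\label{lem:generic}
The tuples $m$ with $\varsigma(m)=0$ form a proper algebraic subset of the space
of all tuples of forms of degrees $2,\dots,J$.
\end{lem}

Thus every $f\in H^\beta$ supported in the unit ball whose moments avoid this
null set is in $\cF(\beta,C_0)$ for some $C_0$. The minimax risk is
\[
\cR_n^*=\inf_{\wh f}\ \sup_{f\in\cF(\beta,C_0)}\ \sup_\pi\ \E\,D(\wh f,f)^2,
\]
where estimators may be randomized. Throughout, $\beta>1$ and $C_0$ is large
enough in terms of $d$ and $\beta$.

\section{A non-local means method for projections}\label{sec:method}

We split the images into two halves $I_1$ and $I_2$. The first is used to learn
how weighted means relate to orientations, and the second to estimate $f$.

\subsection{Weighted means}

We summarize an image $Y$ by the vectors
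\[
z^{(a)}(Y)=\big(\langle Y,y_a^j\rangle\big)_{j=2,\dots,J},\qquad a=1,\dots,d-1.
\]
Without noise, $z^{(a)}(P_Uf)=m(Ue_a)$, where $Ue_a$ is the $a$th column of $U$.

Let $\cT$ be the set of tuples $m'$ with $\varsigma(m')\ge1/(2C_0)$ whose
coefficients are bounded in modulus by one plus the largest value possible over
$\cF(\beta,C_0)$. Since $N$ is odd, $u_a|u|^{N-1}$ is a form of degree $N$. For
$m'\in\cT$, let $A_{m'}\in\mathcal W^d$ be the least-norm solution of
$A_{m'}(m'(u))=u|u|^{N-1}$. Its coefficients are $O(1)$, and
\begin{equation}\label{inverse}
A_{m'}(m'(u))=u,\qquad u\in S.
\end{equation}
So $A_m$ reads the orientation off the noiseless means.

\subsection{Removing the noise bias}

Draw new independent white noises $W_i'$ and set
\[
\wt Y_i=Y_i+\ii\sigma W_i'=P_{U_i}f+\sigma V_i,\qquad V_i=W_i+\ii W_i'.
\]
The law of $V_i$ is invariant under multiplication by $e^{\ii\theta}$, so
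homogeneous polynomials of positive degree in $V_i$ have mean zero. Hence, as in
\cite{Ste,NS}, every polynomial $\Phi$ in finitely many linear functionals
satisfies
\begin{equation}\label{unbiased}
\E[\Phi(\wt Y_i)\mid U_i]=\Phi(P_{U_i}f).
\end{equation}

\subsection{Calibration}

For $m'\in\cT$, the polynomial map
\[
r_{m'}(z)=\big(m'(A_{m'}(z))-z,\ A_{m'}(z)\cdot A_{m'}(z)-1\big)
\]
vanishes on $m'(S)$. With $\wt Z_i=z^{(1)}(\wt Y_i)$, define
\[
\Gamma(m')=\max_s\Big|\ave_{i\in I_1}r_{m'}(\wt Z_i)\,s(\wt Z_i)\Big|,
\]
where $s$ ranges over the monomials of degree at most $JN^2$. Let $\wh m$
minimize $\Gamma$ over the points of $\cT$ with coefficients in $n^{-1}\mathbb Z$,
and put $\wh A=A_{\wh m}$. For $i\in I_2$, let $\wt U_i$ be the complex
$d\times(d-1)$ matrix with columns $\wh A(z^{(a)}(\wt Y_i))$.

\subsection{Polynomial regression}

To keep the target real we use the Hartley transform
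$Hf(\xi)=\int f(x)\cas(\xi\cdot x)\,dx$, where $\cas=\cos+\sin$. The operator
$(2\pi)^{-d/2}H$ is an isometric involution of $L^2(\R^d)$, and
$H(P_Uf)(\xi)=Hf(U\xi)$. For each radius $\rho$, the images therefore provide
noisy values of $u\mapsto Hf(\rho u)$ at the points $U_i\omega$,
$\omega\in S^{d-2}$.

Choose a bandwidth $k\ge1$ and let $\ell=\lceil8k\rceil$. Let $\cH_\ell$ be the
space of real harmonic polynomials on $\R^d$ of degree at most $\ell$. Its
dimension is $p\asymp k^{d-1}$. Let $b=(b_1,\dots,b_p)^\top$ be a basis of it,
orthonormal in $L^2(S)$. Define
\[
\wh M=\Re\ave_{i\in I_2}\ave_\omega b(\wt U_i\omega)\,b(\wt U_i\omega)^\top,
\qquad
\wh v_\rho=\Re\ave_{i\in I_2}\ave_\omega b(\wt U_i\omega)\,H\wt Y_i(\rho\omega).
\]
If the least eigenvalue of $\wh M$ is at least $1/(4C_0)$, set
\begin{equation}\label{estimator}
\wh h(\rho u)=b(u)^\top\wh M^{-1}\wh v_\rho,\qquad u\in S,\ \rho\le k,
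\end{equation}
and $\wh h=0$ at higher frequencies. Otherwise set $\wh h=0$ everywhere. The
estimator $\wh f_k$ is the projection of $(2\pi)^{-d}H\wh h$ onto the $L^2$ ball
of radius $C_0$.

Formula \eqref{estimator} is a weighted average of the transformed images. Given
$\wh A$ and $\wh M$, the weight of an image depends on that image only through
its means, as in the NLM-average filter studied in \cite{ASW}.

\section{Oracle bounds and minimax results}\label{sec:results}

\subsection{The orientation oracle}

As a benchmark, suppose that an oracle reveals $U_1,\dots,U_n$. We then recover
the familiar rate of tomography \cite{JS,KT}.

\begin{thm}\label{thm:oracle}
If $\sigma\ge n^{-1/2}$ and the orientations are observed, the minimax risk is of
order
\[
\cR^{\rm OO}:=1\wedge(\sigma^2/n)^{2\beta/(2\beta+d+1)}.
\]
\end{thm}

\subsection{The minimax rate without the oracle}

Define
\begin{equation}\label{kn}
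\Psi(k)=k\log(1+\sigma^2k),\qquad
k_n=\min\big\{k\ge1:\ k^{2\beta+d+1}e^{\Psi(k)}\ge n/\sigma^2\big\}.
\end{equation}

\begin{thm}\label{thm:main}
For $d\in\{2,3\}$, $\beta>1$, $n\ge2$ and $\sigma\ge n^{-1/2}$,
\[
\cR_n^*\asymp k_n^{-2\beta}.
\]
The rate is attained by $\wh f_k$ with $k=ck_n$, for a suitable constant $c>0$
(by the zero estimator if $ck_n<1$ or $n$ is below a constant). The lower bound
remains true if $\pi$ is known to be uniform and $m^f$ is known.
\end{thm}

\subsection{Three noise regimes}

\begin{cor}\label{cor:regimes}
Let $\sigma_n=n^{-1/(2\beta+d-1)}$. For $n$ large,
\[
\cR_n^*\asymp
\begin{cases}
(\sigma^2/n)^{2\beta/(2\beta+d+1)}, & n^{-1/2}\le\sigma\le\sigma_n,\\[3pt]
\big(\sigma^2/\log(e\sigma/\sigma_n)\big)^{\beta}, & \sigma_n\le\sigma\le(\log n)^{-1/2},\\[3pt]
1\wedge\big(\log(1+\sigma^2\log n)/\log n\big)^{2\beta}, & \sigma\ge(\log n)^{-1/2}.
\end{cases}
\]
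\end{cor}

In particular, for $n^{-1/2}\le\sigma\le1$, the oracle rate is attainable if and
only if $\sigma=O(\sigma_n)$. The means locate an orientation to within about
$\sigma$, and $\sigma_n$ is the level at which this error equals the resolution
of the oracle. Past this elbow the achievable resolution is still finer than
$\sigma$, but only by a logarithmic factor. When $\sigma\to\infty$, uniformly
consistent estimation is possible if and only if $\log n/\log\sigma\to\infty$.

\section{Discussion}\label{sec:discussion}

Table~\ref{tab} restates the results in terms of the frequency $k$ up to which
the object can be recovered, the risk being $k^{-2\beta}$.

\begin{table}[h]\centering
\begin{tabular}{|l|l|l|}\hline
\textbf{Orientations}&\textbf{Noise level}&\textbf{Order of the attainable frequency}\\\hline
known&$n^{-1/2}\le\sigma\le n^{1/2}$&$(n/\sigma^2)^{1/(2\beta+d+1)}$\\\hline
unknown&$n^{-1/2}\le\sigma\le\sigma_n$&$(n/\sigma^2)^{1/(2\beta+d+1)}$\\
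unknown&$\sigma_n\le\sigma\le(\log n)^{-1/2}$&$\sigma^{-1}\sqrt{\log(e\sigma/\sigma_n)}$\\
unknown&$\sigma$ fixed&$\log n/\log\log n$\\\hline
\end{tabular}
\caption{Attainable frequencies.}\label{tab}
\end{table}

In the intermediate regime, the logarithm of the sample size grows like the
square of the attainable frequency. Rosenthal and Henderson \cite{RH} use a
relation of this shape to describe experimental reconstructions. Experiments
involve many effects absent from \eqref{model}, but our result shows that
unknown orientations alone can produce such a relation.

There is no conflict with the polynomial sample sizes of \cite{BBK,FLS}. Those
hold for a fixed generic object in a space of fixed dimension, whereas ours is a
worst case over a smoothness class. The hard objects have generic coarse
structure and fine detail, with nothing in between that would tie the two
together. Signals with gaps in their spectrum are also behind the lower bound of
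\cite{BNR}. Faster rates may hold for objects with energy at all scales, as they
do for shifted curves \cite{DFZ}.

Our analysis has several limits. Objects with an exact symmetry have
$\varsigma(m)=0$ and are not covered by the upper bound. The model has no
in-plane shifts and no contrast transfer function. The bandwidth depends on
$\beta$. Finally, $J$ and $N$ were chosen to make Lemma~\ref{lem:generic} easy to
prove. The calibration step examines only polynomially many candidates, but it
is not practical as stated, and we report no experiments.

\section{Proofs}\label{sec:proofs}

\subsection{Preliminary results}

\subsubsection{Some algebra}

\begin{proof}[Proof of Lemma~\ref{lem:generic}]
The maximal minors of $T_m$ are polynomials in the coefficients of $m$, so it is
enough to find one tuple for which $T_m$ is onto. Take $m_{2a}=u_a^{2a}$ and
$m_{2a+1}=u_a^{2a+1}$ for $a=1,\dots,d$. Assign the remaining $d(d-1)$ degrees
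$j$ to the ordered pairs $(a,a')$ with $a\ne a'$, and take
$m_j=u_a^{j-1}u_{a'}$.

Let $u^\alpha$ be a monomial of degree $451$, and choose $a$ with
$\alpha_a\ge150$. For each $a'\neq a$, we produce $u_{a'}^{\alpha_{a'}}$ from a
power of $u_{a'}^{2a'}$ and at most five copies of $u_a^{j-1}u_{a'}$. In total
this uses a power of $u_a$ of at most $2\cdot5\cdot12=120$. The remaining
exponent of $u_a$ is at least $30\ge2a(2a-1)$, so it is a nonnegative integer
combination of $2a$ and $2a+1$. Hence $u^\alpha$ is a product of the $m_j$.
\end{proof}

The next lemma says that the unparametrized set $m(S)$ determines its
parametrization up to an isometry, with Lipschitz stability.

\begin{lem}[Rigidity]\label{lem:rigid}
Let $m,m'\in\cT$ and $\epsilon=\sup_{u\in S}|r_{m'}(m(u))|$. There is $Q\in O(d)$
such that $\sup_{u\in S}|A_{m'}(m(u))-Qu|\preceq\epsilon$.
\end{lem}

\begin{proof}
The components of $\Phi=A_{m'}\circ m$ are forms of degree $N$ with bounded
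coefficients, so we may assume that $\epsilon$ is small. On $S$ we have
$m'(\Phi)=m+O(\epsilon)$ and $|\Phi|^2=1+O(\epsilon)$.

Let $a\in\C^d$ with $|a|\le2$. Since $m'\in\cT$, there is $B$ in the
complexification of $\mathcal W$, with bounded coefficients, such that
$(a\cdot x)^N=B(m'(x))$ for all $x\in\R^d$. Thus
$(a\cdot\Phi)^N=B\circ m+O(\epsilon)$ on $S$, where $B\circ m$ is a form of degree
$N$. Along a great circle parametrized by arc length, write
$\Phi=\sum_jc_je^{\ii j\theta}$, the sum being over odd $j$ with $|j|\le N$. We
have shown that
\begin{equation}\label{highfreq}
\text{the Fourier coefficients of $(a\cdot\Phi)^N$ of order greater than $N$ are $O(\epsilon)$.}
\end{equation}

Let $\delta=\max_{j\ge3}|c_j|$. We first claim that $\delta\to0$ uniformly as
$\epsilon\to0$. If not, compactness gives a limit $\Phi$ that satisfies
\eqref{highfreq} with $\epsilon=0$ and has degree $j\ge3$. For
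$a=\bar c_j/|c_j|$, the coefficient of order $Nj$ of $(a\cdot\Phi)^N$ is
$|c_j|^N\neq0$, a contradiction.

Since $c_{-j}=\bar c_j$ and $\sum_j|c_j|^2=1+O(\epsilon)$, it follows that
$|c_1|\ge1/2$ for small $\epsilon$. Take $a=\bar c_1/|c_1|+a'$ with $|a'|\le1/2$,
and put $\gamma_j=a\cdot c_j$, so that $|\gamma_1|\ge1/4$. Expand
$(a\cdot\Phi)^N$ around $\gamma_1e^{\ii\theta}+\gamma_{-1}e^{-\ii\theta}$. For
odd $j\ge3$, its coefficient of order $N-1+j$ is
\[
N\gamma_1^{N-1}\gamma_j+O\Big(\sum_{j'>j}|\gamma_{j'}|\Big)+O(\delta^2).
\]
By \eqref{highfreq} and downward induction from $j=N$, we get
$|a\cdot c_j|\preceq\epsilon+\delta^2$ for all $j\ge3$. As $a'$ is arbitrary,
$\delta\preceq\epsilon+\delta^2$, and so $\delta\preceq\epsilon$.

Consequently $\Phi''+\Phi=O(\epsilon)$ along every great circle. Summing over
$d-1$ orthogonal directions gives $(\Delta_S+d-1)\Phi=O(\epsilon)$. The kernel of
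this operator consists of the linear functions, and $\Phi$ has bounded degree.
Hence $\Phi(u)=Bu+O(\epsilon)$ for a real matrix $B$. Finally
$B^\top B=I+O(\epsilon)$, and we take for $Q$ the orthogonal polar factor of $B$.
\end{proof}

\begin{lem}\label{lem:orbit}
If $f,f'\in\cF(\beta,C_0)$ and $m^f=m^{f'}$, then $\|f-f'\|\preceq D(f',f)$.
\end{lem}

\begin{proof}
Let $m=m^f$ and $\delta=\|f\circ Q-f'\|$. The moment forms of $f\circ Q$ are
$m(Q\,\cdot)$, so $|m(Qu)-m(u)|\preceq\delta$ on $S$. Applying $A_m$ and
\eqref{inverse} gives $\|Q-I\|\preceq\delta$. Then
$\|f\circ Q-f\|\preceq\|Q-I\|\,\|f\|_{H^1}\preceq\delta$. (If $Q$ is near $I$,
integrate along a path of rotations. Otherwise the bound is trivial.) The
triangle inequality concludes the proof.
\end{proof}

\subsubsection{Some analysis}

\begin{lem}\label{lem:harm}
Let $F\in\cH_\ell$ and $t\ge0$. With norms in $L^2(S)$ and suprema over
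$\delta\in\C^d$, $|\delta|\le t$,
\begin{gather*}
\big\|\sup|F(\cdot+\delta)|\big\|\le(1+2t)^\ell\|F\|,\qquad
\big\|\sup|F(\cdot+\delta)-F|\big\|\le t(1+2t)^\ell\|\nabla F\|,\\
\sup|b(u+\delta)|\le\sqrt p\,(1+2t)^\ell\quad\text{for all }u\in S.
\end{gather*}
Moreover $\|\nabla F\|\le2\ell\|F\|$ and $\|\nabla F\|^2\le2\|\nabla_SF\|^2$, where
$\nabla_S$ is the spherical gradient.
\end{lem}

\begin{proof}
If $F$ is homogeneous of degree $l$, then $\|\nabla_SF\|^2=l(l+d-2)\|F\|^2$ and
$\|\nabla F\|^2=l(2l+d-2)\|F\|^2\le4l^2\|F\|^2$. Partial derivatives of harmonic
polynomials are harmonic, and homogeneous harmonics of different degrees are
orthogonal. This proves the last two claims. By iteration, the tensor of $j$th
derivatives satisfies
\[
\|\nabla^jF\|\le 2^jj!\tbinom\ell j\|F\|.
\]
Taylor's formula gives $|F(u+\delta)|\le\sum_jt^j|\nabla^jF(u)|/j!$, and the first
bound follows. The second follows from the first, applied to each $\partial_aF$.
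For the third, $\sum_a|\nabla^jb_a(u)|^2$ is invariant under rotations. It
therefore equals its mean over $S$, which is at most $p\,(2^jj!\binom\ell j)^2$.
Taylor's formula applies again.
\end{proof}

\begin{lem}\label{lem:ext}
For $g:S^{d-2}\to\C$ and $\rho>0$,
\[
\int_{|y|\le1}\big|\ave_\omega g(\omega)\cas(\rho\omega\cdot y)\big|^2dy
\preceq\rho^{2-d}\ave_\omega|g(\omega)|^2.
\]
\end{lem}

\begin{proof}
This is clear for $d=2$. For $d=3$, it suffices to treat
$e^{\pm\ii\rho\omega\cdot y}$ in place of $\cas(\rho\omega\cdot y)$. Bound the
indicator of the disc by $Ce^{-|y|^2/2}$. The integral is then at most
$C\ave_{\omega,\omega'}|g(\omega)g(\omega')|e^{-\rho^2|\omega-\omega'|^2/2}$. This
kernel has average $O(1/\rho)$ in each variable, so Schur's test applies.
\end{proof}

\subsubsection{Some probability}

\begin{lem}\label{lem:mom}
Let $G$ be a standard Gaussian vector of fixed dimension. For fixed $K\geq1$ and
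all $k\ge1$, we have $\E(1+\sigma|G|)^{Kk}\le C_Ke^{C_K\Psi(k)}$.
\end{lem}

\begin{proof}
If $\sigma^2k\le1$, the left side is at most
$\E e^{Kk\sigma|G|}\le Ce^{CK^2\sigma^2k^2}$, and $\Psi(k)\ge\sigma^2k^2\log2$.
Otherwise, Minkowski's inequality bounds it by $(1+C\sigma\sqrt{Kk})^{Kk}$, which
is at most $(1+\sigma^2k)^{C_Kk}$.
\end{proof}

We also use the following matrix moment inequality \cite[Theorem A.1]{CGT}. Let
$X_i$ be independent, symmetrically distributed, self-adjoint $p\times p$
matrices, with $p\ge3$. Let $q\ge2$ and $r\ge q\vee2\log p$. Then
\begin{equation}\label{CGT}
\Big(\E\big\|\textstyle\sum_iX_i\big\|^q\Big)^{1/q}\le
\sqrt{er}\,\big\|\sum_i\E X_i^2\big\|^{1/2}+2er\big(\E\max_i\|X_i\|^q\big)^{1/q}.
\end{equation}

For the lower bound, let
\[
L(v)=\exp\big(\langle Y,v\rangle/\sigma^2-\langle v,v\rangle/(2\sigma^2)\big).
\]
For real $v$ this is the density of the law of $v+\sigma W$ with respect to that
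of $\sigma W$. We allow $v$ to be complex, write $L',L''$ for derivatives in $v$,
and write $\|\cdot\|_1$ for the $L^1$ norm under $Y=\sigma W$.

\begin{lem}\label{lem:lik}
For complex $v,w$,
\[
\|L(v)\|_1\le e^{\|\Im v\|^2/\sigma^2},\qquad
\|L'(v)w\|_1\le2e^{\|\Im v\|^2/\sigma^2}\|w\|/\sigma.
\]
For real $v,w,w'$, we have $\|L''(v)(w,w')\|_1\le2\|w\|\|w'\|/\sigma^2$.
\end{lem}

\begin{proof}
Let $x=\|\Im v\|/\sigma$. Then $|L(v)|=L(\Re v)e^{x^2/2}$ and
$L'(v)w=L(v)\langle Y-v,w\rangle/\sigma^2$. Changing measure to $Y=\Re v+\sigma W$
gives the first bound, and also
$\|L'(v)w\|_1\le e^{x^2/2}(1+x)\|w\|/\sigma$. We then use $1+x\le2e^{x^2/2}$. The
last norm equals
$\sigma^{-2}\E|\langle W,w\rangle\langle W,w'\rangle-\langle w,w'\rangle|$.
\end{proof}

\subsection{Proofs of the main results}

\subsubsection{Proof of Theorem~\ref{thm:main}: upper bound}

Since $k_n\le n$ and the zero estimator has bounded risk, we may assume that $n$
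is large and $k=ck_n\ge1$, with $c<1$ fixed below. Let $G_i$ be the orthogonal
projection of $V_i$ onto the span of the monomials $y_a^j$ that define the means.
It is a standard Gaussian vector of fixed dimension, independent of $U_i$, and
\[
z^{(a)}(\wt Y_i)=m(U_ie_a)+O(\sigma|G_i|),\qquad m=m^f.
\]

\paragraph{Calibration.}
Let $\eta=\min_Q\sup_{u\in S}|\wh A(m(u))-Qu|$, which is bounded. We show that
\begin{equation}\label{eta}
\E\eta^2\preceq\sigma^2(1+\sigma)^C/n.
\end{equation}
Put $u_i=U_ie_1$, and define $\Gamma_0$ like $\Gamma$ with $m(u_i)$ in place of
$\wt Z_i$. The polynomials $r_{m'}s$ have bounded degree and coefficients. Hence
$\sup_{\cT}|\Gamma-\Gamma_0|\preceq X$, where $X$ is the maximum of
$|\ave_{I_1}(s(\wt Z_i)-s(m(u_i)))|$ over the monomials $s$ of some bounded
degree. The summands are independent, centered by \eqref{unbiased}, and at most
$C\sigma|G_i|(1+\sigma|G_i|)^C$ in modulus. So
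$\E X^2\preceq\sigma^2(1+\sigma)^C/n$.

Some grid point $m'\in\cT$ is within $O(1/n)$ of $m$. As $r_{m'}$ vanishes on
$m'(S)$, it has $\Gamma_0(m')\preceq1/n$. By the definition of $\wh m$, we get
$\Gamma_0(\wh m)\preceq X+1/n$.

The density of $u_i$ is at least $1/C_0$. Apply Hoeffding's inequality to the
Gram matrix of a fixed basis of the polynomials on $S$ of degree at most $JN$.
With probability $1-Ce^{-n/C}$, all such polynomials $R$ satisfy
$\sup_S R^2\preceq\ave_{I_1}R(u_i)^2$. Take for $R$ a component of
$r_{\wh m}\circ m$. By \eqref{inverse}, $R=B\circ m$ on $S$ for a polynomial $B$ of
degree at most $JN^2$ with coefficients $O(\sup_S|R|)$. Thus
\[
\sup_SR^2\preceq\ave_{I_1}R(u_i)B(m(u_i))\preceq\Gamma_0(\wh m)\,\sup_S|R|.
\]
Lemma~\ref{lem:rigid} gives $\eta\preceq X+1/n$ on this event. Since
$\sigma^2\ge1/n$, this proves \eqref{eta}.

\paragraph{Preparation.}
Condition on the first half of the data, and suppose that $\eta\ell\le c_0$ for a
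small constant $c_0$. Let $Q$ attain the minimum in the definition of $\eta$.
Replacing $(f,U_i)$ by $(f\circ Q^\top,QU_i)$ changes neither the data, nor the
loss, nor the bounds on $\pi$ and $\|f\|_{H^\beta}$. So we may take $Q=I$.

Let $\wh U_i$ be the real matrix obtained like $\wt U_i$ from the noiseless
means. For all $\omega\in S^{d-2}$,
\[
|\wh U_i\omega-U_i\omega|\le2\eta,\qquad
|\wt U_i\omega-U_i\omega|\le t_i:=C\big(\eta+\sigma|G_i|(1+\sigma|G_i|)^N\big).
\]
Note that $t_i$ is independent of $U_i$, and that $U_i\omega$ has a density on $S$
between $1/C_0$ and $C_0$.

Let $q=40\beta$. We have $1+2t_i\le(1+C\eta)(1+\sigma|G_i|)^C$. By
Lemma~\ref{lem:mom} and Cauchy--Schwarz, there is a constant $C_1\geq1$, not
depending on $c$, such that $\Lambda=e^{C_1\Psi(k)}$ satisfies
\begin{equation}\label{Lambda}
\E\,(1+|G_i|^2)(1+2t_i)^{2q\ell}\preceq\Lambda,\qquad
\E\,t_i^2(1+2t_i)^{4\ell}\preceq(\eta^2+\sigma^2)\Lambda.
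\end{equation}
As $\Psi(k)\ge\log(1+\sigma^2)$, we may also assume that the right side of
\eqref{eta} is $O(\sigma^2\Lambda/n)$.

Now fix $c=1/(20C_1)$. Since $k_n>1$, equality holds in \eqref{kn}, so
$k_n^{2\beta+d+1}e^{\Psi(k_n)}=n/\sigma^2\le n^2$. Together with
$\Psi(k)\le c\Psi(k_n)$, this gives $\Lambda\le e^{\Psi(k_n)}\wedge n^{1/10}$ and
$p\preceq n^{2/3}$. Therefore
\begin{equation}\label{budget}
p\Lambda\preceq n^{4/5},\qquad \sigma^2\Lambda/n\le k_n^{-2\beta-d-1}.
\end{equation}

\paragraph{The Gram matrix.}
Write $\wh M=\ave_{I_2}M_i$. By \eqref{unbiased},
$\E M_i=\E\ave_\omega b(\wh U_i\omega)b(\wh U_i\omega)^\top$. Let $\theta\in\R^p$
be a unit vector and $F=\theta^\top b$. Lemma~\ref{lem:harm} with $t=2\eta$ gives
$\E\ave_\omega|F(\wh U_i\omega)-F(U_i\omega)|^2\preceq(\eta\ell)^2$. So if $c_0$ is
small enough,
\begin{equation}\label{gram}
1/(2C_0)\le\E\ave_\omega F(\wh U_i\omega)^2=\theta^\top(\E M_i)\theta\le2C_0.
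\end{equation}
The same lemma gives $\|M_i\|\le p(1+2t_i)^{2\ell}$ and
\[
|M_i\theta|^2\le p(1+2t_i)^{2\ell}\ave_\omega\sup_{|\delta|\le t_i}|F(U_i\omega+\delta)|^2.
\]
Integrating over $U_i$ first and using \eqref{Lambda}, we find
$\|\E M_i^2\|\preceq p\Lambda$. By symmetrization, \eqref{CGT} and \eqref{budget},
\[
\big(\E\|\wh M-\E\wh M\|^q\big)^{1/q}\preceq
\sqrt{\frac{p\Lambda\log n}n}+\frac{n^{1/q}p\Lambda\log n}n\preceq n^{-1/20}.
\]
Hence the least eigenvalue of $\wh M$ is at least $1/(4C_0)$, except with
probability $O(n^{-2\beta})$.

\paragraph{Approximation.}
For $\rho\le k$, let $h_\rho(u)=Hf(\rho u)$, and let $F_\rho=b^\top\theta_\rho$ be
its projection onto $\cH_\ell$ in $L^2(S)$. Polynomials of degree at most $\ell$
agree on $S$ with elements of $\cH_\ell$. Expanding $\cas(\rho u\cdot x)$ to order
$\ell$ therefore gives
\[
\|h_\rho-F_\rho\|\preceq k^{\ell+1}/(\ell+1)!\le e^{-8k}.
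\]
Let $a_\rho=\|\nabla F_\rho\|$. By Lemma~\ref{lem:harm},
$a_\rho^2\le2\|\nabla_Sh_\rho\|^2$, so
\begin{equation}\label{arho}
\int_0^ka_\rho^2\,\rho^{d-1}d\rho\preceq\int|\xi|^2|\nabla Hf(\xi)|^2d\xi
\preceq\sum_{j=1}^d\|x_jf\|_{H^1}^2\preceq1.
\end{equation}

\paragraph{Bias and variance.}
We have $\wh v_\rho-\wh M\theta_\rho=\Re\ave_{I_2}(\zeta_i+\zeta_i')$, where
\[
\zeta_i=\ave_\omega b(\wt U_i\omega)\big[h_\rho(U_i\omega)-F_\rho(\wt U_i\omega)\big],
\qquad
\zeta_i'=\sigma\ave_\omega b(\wt U_i\omega)\,HV_i(\rho\omega).
\]
By \eqref{unbiased},
\[
\E(\zeta_i+\zeta_i')=\E\ave_\omega b(\wh U_i\omega)\big[h_\rho(U_i\omega)-F_\rho(\wh U_i\omega)\big].
\]
Pair this vector with a unit $\theta$, and apply Cauchy--Schwarz, \eqref{gram} and
Lemma~\ref{lem:harm}. This gives
\[
|\E(\zeta_i+\zeta_i')|\preceq e^{-8k}+\eta a_\rho.
\]
For the second moment of $\zeta_i$, we use Lemma~\ref{lem:harm} with $t=t_i$,
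integrate over $U_i$, and apply \eqref{Lambda}:
\[
\E|\zeta_i|^2\preceq p\Lambda\big(e^{-16k}+(\eta^2+\sigma^2)a_\rho^2\big).
\]
The $j$th entry of $\zeta_i'$ is $\sigma\langle V_i,g_j\rangle$, where
$g_j(y)=\ave_\omega b_j(\wt U_i\omega)\cas(\rho\omega\cdot y)$. By
Lemmas~\ref{lem:harm} and~\ref{lem:ext},
$\sum_j\|g_j\|^2\preceq\rho^{2-d}p(1+2t_i)^{2\ell}$. The $g_j$ are functions of
$(U_i,G_i)$, and $V_i-G_i$ is independent of this pair. Hence
\[
\E|\zeta_i'|^2\preceq\sigma^2\,\E\Big[(1+|G_i|^2)\sum_j\|g_j\|^2\Big]
\preceq\sigma^2\rho^{2-d}p\Lambda.
\]
We combine the last three bounds and integrate over $\rho$. Using \eqref{arho}
and $p\Lambda\preceq n$, we obtain
\begin{equation}\label{total}
\int_0^k\E|\wh v_\rho-\wh M\theta_\rho|^2\rho^{d-1}d\rho
\preceq k^de^{-16k}+\eta^2+\sigma^2k^{d+1}\Lambda/n.
\end{equation}

\paragraph{Conclusion.}
When the eigenvalue condition holds, Plancherel's identity bounds
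$\|\wh f_k-f\|^2$ by a constant times
\[
\int_{|\xi|>k}|Hf|^2+\int_0^k\big(\|h_\rho-F_\rho\|^2+|\wh v_\rho-\wh M\theta_\rho|^2\big)\rho^{d-1}d\rho.
\]
The first term is $O(k^{-2\beta})$. By \eqref{total}, \eqref{eta} and
\eqref{budget}, the second term contributes $O(k_n^{-2\beta})$ to the risk. On the
excluded events the loss is at most $4C_0^2$. Their probability is at most
\[
Cn^{-2\beta}+\P(\eta\ell>c_0)\preceq n^{-2\beta}+k^2\,\E\eta^2\preceq k_n^{-2\beta}.
\]
This proves the upper bound.\qed

\subsubsection{Proof of Theorem~\ref{thm:main}: lower bound}

Let $R_\varphi$ be the rotation by $\varphi$ in the $(x_1,x_2)$-plane, and let
$(r,\vartheta)$ be polar coordinates in that plane. The \emph{orders} of a
function are the frequencies present in its Fourier series in $\vartheta$. For
$d=2$ the coordinate $x_3$ below is to be ignored.

Let $f_0$ be a smooth radial bump times a polynomial of degree at most $J$. The
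moments of such a function up to degree $J$ can be prescribed freely. By
Lemma~\ref{lem:generic} we can thus arrange that $\varsigma(m^{f_0})>0$, and for
$C_0$ large, $f_0\in\cF(\beta,C_0-1)$. The orders of $f_0$ are at most $J$ in
modulus.

Let $k$ be an integer larger than $J$ and than a suitable constant. Our
hypotheses are of the form $f_0+g$. Here $g$ is supported in
$\Omega=\{1/4<r<1/2,\ |x_3|<1/4\}$, has $\|g\|_{H^\beta}\le1$, and has only orders
of modulus at least $k$. Such a $g$ is orthogonal to all polynomials of degree at
most $J$. So the hypotheses belong to $\cF(\beta,C_0)$ and share the same $m$.
Replacing an estimator by a nearest hypothesis for $D$ and using
Lemma~\ref{lem:orbit}, we may work with the ordinary $L^2$ loss.

Take $\pi$ uniform. An orientation can then be generated as $R_\varphi U$, with
$U$ and $\varphi$ independent and uniform. We reveal $U$ to the statistician. The
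mean of the image is $P_U(f\circ R_\varphi)$, and
$s(\varphi)=P_U(f_0\circ R_\varphi)$ is a real trigonometric polynomial of degree
at most $J$ with bounded coefficients in $L^2$. Hence
$\|\Im s(\varphi\pm\ii t)\|\le C\sinh(Jt)$.

Put $t=c_1\log(1+\sigma^2k)$. We use $\sinh x\le xe^x$ and
$\sqrt{1+x}\,\log(1+x)\le x$. For a small enough constant $c_1$, they give
\begin{equation}\label{strip}
\|\Im s(\varphi\pm\ii t)\|^2/\sigma^2\le kt/2,\qquad kt=c_1\Psi(k).
\end{equation}
Below we shift the contour of integration in $\varphi$. The integrands involve
finitely many Gaussian variables, and are entire and periodic in $\varphi$ for
each value of these variables.

\paragraph{Two hypotheses.}
Let $g=c_2k^{-\beta}\chi(r,x_3)\cos(k\vartheta)$, with $\chi$ a fixed smooth bump
supported in $\Omega$. Its derivatives of order $j$ are $O(c_2k^{j-\beta})$. By
interpolation, $\|g\|_{H^\beta}\le1$ for small $c_2$, while
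$\|g\|\asymp k^{-\beta}$. We compare $f_0+g$ with $f_0-g$.

The function $w(\varphi)=P_U(g\circ R_\varphi)$ satisfies
$w(\varphi+\pi/k)=-w(\varphi)$. So the image has mean $s(\varphi)+w(\varphi)$
under the first hypothesis. After a shift of $\varphi$, it has mean
$s(\varphi+\pi/k)+w(\varphi)$ under the second. Condition on
$\psi=\varphi\bmod2\pi/k$, and subtract $w(\varphi)=w(\psi)$ from the image. The
two laws then have densities $E(\psi)$ and $E(\psi+\pi/k)$, where
\[
E(\psi)=\frac1k\sum_{a=0}^{k-1}L\big(s(\psi+2\pi a/k)\big)
=\sum_{j\in k\mathbb Z}L_je^{\ii j\psi},\qquad
L_j=\ave_\varphi L(s(\varphi))e^{-\ii j\varphi}.
\]
This is the classical aliasing formula for the trapezoidal rule \cite{TW}.
Shifting the contour by $\mp\ii t$, Lemma~\ref{lem:lik} and \eqref{strip} give
$\|L_j\|_1\le e^{-|j|t+kt/2}$. The term $j=0$ cancels in
$E(\psi)-E(\psi+\pi/k)$. When $kt\ge1$, the total variation distance between the
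laws of the $n$ images is therefore $O(ne^{-c_1\Psi(k)/2})$. By Le Cam's two-point
bound, there is a constant $C_2$ such that
\begin{equation}\label{LB1}
\Psi(k)\ge C_2\log n\quad\Longrightarrow\quad\cR_n^*\succeq k^{-2\beta}.
\end{equation}

\paragraph{Many hypotheses.}
Let $\vartheta_a=2\pi a/k$ for $0\le a<k$, and
\[
K(\vartheta)=\cos(2k\vartheta)\left(\frac{\sin(k\vartheta/2)}{k\sin(\vartheta/2)}\right)^2.
\]
This is a modulated Fej\'er kernel, whose frequencies have modulus strictly
between $k$ and $3k$. It satisfies
\[
K(\vartheta_a-\vartheta_{a'})=\mathbf 1_{\{a=a'\}},\qquad
\sum_a|K(\vartheta-\vartheta_a)|\le1,\qquad
|K(\vartheta)|\preceq(1+k|\vartheta|)^{-2}\ \text{ for }|\vartheta|\le\pi.
\]
Take $\asymp k^{d-1}$ disjointly supported translates $\chi_\alpha(r,x_3)$ of a
smooth bump of height $1$ and width $\asymp1/k$, all inside $\Omega$. Set
\[
e_{\alpha,a}=c_2k^{-\beta}\chi_\alpha(r,x_3)K(\vartheta-\vartheta_a),\qquad
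g_\tau=\sum_{\alpha,a}\tau_{\alpha,a}e_{\alpha,a},\qquad\tau_{\alpha,a}\in\{-1,1\}.
\]
There are $\asymp k^d$ signs. By Bernstein's inequality in $\vartheta$, the
derivatives of $g_\tau$ of order $j$ are $O(c_2k^{j-\beta})$, so
$\|g_\tau\|_{H^\beta}\le1$ for small $c_2$. For $T=\sum_ax_aK(\cdot-\vartheta_a)$,
quadrature on $6k$ equispaced points is exact for $T^2$ and gives
$\ave T^2\ge\sum_ax_a^2/(6k)$. Hence
\begin{equation}\label{hamming}
\|g_\tau-g_{\tau'}\|^2\succeq k^{-2\beta-d}\,\#\{(\alpha,a):\tau_{\alpha,a}\ne\tau'_{\alpha,a}\}.
\end{equation}
Each $|e_{\alpha,a}|$ is bounded by
$Ck^{-\beta}\sum_{j\ge1}j^{-2}\mathbf 1_{B_j}$, for balls $B_j$ of radius $C/k$.
Any projection of $\mathbf 1_{B_j}$ has norm $O(k^{-(d+1)/2})$. So every
projection of $e_{\alpha,a}$ has norm at most $\sigma\epsilon$, where
\[
\epsilon=Ck^{-\beta-(d+1)/2}/\sigma.
\]

Consider two hypotheses $f_0+g\pm e$ that differ in one sign. Let
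$\gamma(\varphi)=P_U(g\circ R_\varphi)$ and $w(\varphi)=P_U(e\circ R_\varphi)$. Given
$U$, the image has densities $p_\pm=\ave_\varphi L(s+\gamma\pm w)$, and
\[
p_+-p_-=\int_{-1}^1\ave_\varphi L'(s+\gamma+xw)w\,dx.
\]
Since $\|\gamma+xw\|\preceq k^{-\beta}$, the bound on $L''$ in Lemma~\ref{lem:lik}
shows that this differs from $2\ave_\varphi L'(s)w$ by
$O(\epsilon k^{-\beta}/\sigma)$ in $L^1$.

Split $w=w_++w_-$ into positive and negative frequencies. They all exceed $k$ in
modulus, so by Parseval's identity
$\ave_\varphi\|w_\pm(\varphi\pm\ii t)\|\le e^{-kt}\sigma\epsilon$. Shift the contour
by $\pm\ii t$ in the term with $w_\pm$. Lemma~\ref{lem:lik} and \eqref{strip} give
$\|\ave_\varphi L'(s)w\|_1\preceq\epsilon e^{-kt/2}$. Altogether,
\[
\|p_+-p_-\|_1\preceq\epsilon\kappa,\qquad\kappa=e^{-c_1\Psi(k)/2}+k^{-\beta}/\sigma.
\]

We convert this into a Hellinger bound. Let
$\Delta_j=\int|p_+-p_-|^j/(p_++p_-)^{j-1}$. The integrand is jointly convex in
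$(p_+,p_-)$, so $\Delta_j$ can only increase if $\varphi$ is revealed. In that case
we have two Gaussian laws with means at most $2\sigma\epsilon$ apart. Using
$|x-y|/(x+y)\le1\wedge|\log(x/y)|$, we get $\Delta_j\preceq\epsilon^j$ for $j=2,4$.
H\"older's inequality gives $\Delta_2\le\Delta_1^{2/3}\Delta_4^{1/3}$. The squared
Hellinger distance is at most $\Delta_2$, and is therefore
$O(\epsilon^2(1\wedge\kappa)^{2/3})$, uniformly in $U$. Assouad's lemma
\cite[Theorem 2.12]{Tsy} and \eqref{hamming} now give, for a small constant $c_3$,
\begin{equation}\label{LB2}
\frac n{\sigma^2}\,k^{-2\beta-d-1}(1\wedge\kappa)^{2/3}\le c_3
\quad\Longrightarrow\quad\cR_n^*\succeq k^{-2\beta}.
\end{equation}

\paragraph{Conclusion.}
Let $k=\lceil C_3k_n\rceil$ for a large constant $C_3$, and let $\Psi_n=\Psi(k_n)$.
Then $\Psi(k)\ge C_3\Psi_n$ and $n/\sigma^2\le k_n^{2\beta+d+1}e^{\Psi_n}$. The
quantity on the left of \eqref{LB2} is thus at most
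$C_3^{-1}e^{\Psi_n}(1\wedge\kappa)^{2/3}$. There are three cases.
\begin{enumerate}
\item If $\Psi_n\le1$, then \eqref{LB2} applies.
\item If $1<\Psi_n\le\frac{\beta-1}2\log k_n$, then $\sigma^2k_n^2\ge\Psi_n>1$, so
$k^{-\beta}/\sigma\le k_n^{1-\beta}\le e^{-2\Psi_n}$. For $C_3\ge4/c_1$ we get
$\kappa\le2e^{-2\Psi_n}$, and \eqref{LB2} applies again.
\item Otherwise $\log k_n\preceq\Psi_n$. Since $\log\sigma^2\le\Psi_n$, we have
\[
\log n\le\log\sigma^2+(2\beta+d+1)\log k_n+\Psi_n\preceq\Psi_n,
\]
and \eqref{LB1} applies.
\end{enumerate}
In each case $\cR_n^*\succeq k_n^{-2\beta}$.\qed

\subsubsection{Proof of Theorem~\ref{thm:oracle}}

Let $k_0=1\vee(n/\sigma^2)^{1/(2\beta+d+1)}$. If $k_0=1$, use the zero estimator.
Otherwise use \eqref{estimator} with $\wt U_i=U_i$ and $k=k_0$. The proof of the
upper bound applies with $\eta=t_i=0$ and $\Lambda=1$, and gives the risk
$O(k_0^{-2\beta})$. In the lower bound, the estimate $\Delta_2\preceq\epsilon^2$ was
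obtained with the whole orientation revealed. So \eqref{LB2} holds for the oracle
with $\kappa=1$, and we take $k=\lceil C_3k_0\rceil$.\qed

\subsubsection{Proof of Corollary~\ref{cor:regimes}}

Suppose first that $\sigma^2\log n\le1$. Put $x=(\sigma/\sigma_n)^{2\beta+d-1}$ and
$y=\sigma k_n$. Then \eqref{kn} reads $y^{2\beta+d+1}e^{\Psi(k_n)}=x$, where
$\Psi(k_n)\le y^2$. If $x\le1$, then $y\le1$ and $y\asymp x^{1/(2\beta+d+1)}$,
which is the first regime. If $x\ge1$, note that
$\Psi(k_n)\le2\log n\le2/\sigma^2$, which forces $\sigma^2k_n\preceq1$. Hence
$\Psi(k_n)\asymp y^2$ and $y^2\asymp\log(ex)$, which is the second regime.

Now suppose that $\sigma^2\log n\ge1$ and $\sigma\le n^{1/5}$. The bound
$\Psi(k_n)\le2\log n$ forces $k_n\preceq\log n$, so \eqref{kn} gives
$\Psi(k_n)\asymp\log n$. This means that
$k_n\asymp\log n/\log(1+\sigma^2\log n)$. Finally, if $\sigma>n^{1/5}$, then $k_n$
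and the stated rate are both of order one.\qed

\begin{thebibliography}{99}\small
\bibitem{ASW} Arias-Castro, E., Salmon, J., Willett, R.: Oracle inequalities and minimax rates for non-local means and related adaptive kernel-based methods. arXiv:1112.4434 (2011)
\bibitem{BBK} Bandeira, A.S., Blum-Smith, B., Kileel, J., Niles-Weed, J., Perry, A., Wein, A.S.: Estimation under group actions: recovering orbits from invariants. Appl. Comput. Harmon. Anal. \textbf{66} (2023)
\bibitem{BNR} Bandeira, A.S., Niles-Weed, J., Rigollet, P.: Optimal rates of estimation for multi-reference alignment. Math. Stat. Learn. \textbf{2} (2020)
\bibitem{BB1} Basu, S., Bresler, Y.: Uniqueness of tomography with unknown view angles. IEEE Trans. Image Process. \textbf{9}, 1094--1106 (2000)
\bibitem{BB2} Basu, S., Bresler, Y.: Feasibility of tomography with unknown view angles. IEEE Trans. Image Process. \textbf{9}, 1107--1122 (2000)
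\bibitem{BBS} Bendory, T., Bartesaghi, A., Singer, A.: Single-particle cryo-electron microscopy: mathematical theory, computational challenges, and opportunities. IEEE Signal Process. Mag. \textbf{37} (2020)
\bibitem{BG} Bontemps, D., Gadat, S.: Bayesian methods for the shape invariant model. Electron. J. Stat. \textbf{8} (2014)
\bibitem{CGT} Chen, R.Y., Gittens, A., Tropp, J.A.: The masked sample covariance estimator: an analysis using matrix concentration inequalities. Inf. Inference \textbf{1} (2012)
\bibitem{CSSS} Coifman, R.R., Shkolnisky, Y., Sigworth, F.J., Singer, A.: Graph Laplacian tomography from unknown random projections. IEEE Trans. Image Process. \textbf{17} (2008)
\bibitem{DFC} Delaigle, A., Fan, J., Carroll, R.J.: A design-adaptive local polynomial estimator for the errors-in-variables problem. J. Amer. Statist. Assoc. \textbf{104} (2009)
\bibitem{DFZ} Dou, Z., Fan, Z., Zhou, H.H.: Rates of estimation for high-dimensional multireference alignment. Ann. Statist. \textbf{52} (2024)
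\bibitem{FT} Fan, J., Truong, Y.K.: Nonparametric regression with errors in variables. Ann. Statist. \textbf{21} (1993)
\bibitem{FLS} Fan, Z., Lederman, R.R., Sun, Y., Wang, T., Xu, S.: Maximum likelihood for high-noise group orbit estimation and single-particle cryo-EM. Ann. Statist. \textbf{52} (2024)
\bibitem{Gon} Goncharov, A.B.: Methods of integral geometry and recovering a function with compact support from its projections in unknown directions. Acta Appl. Math. \textbf{11} (1988)
\bibitem{JS} Johnstone, I.M., Silverman, B.W.: Speed of estimation in positron emission tomography and related inverse problems. Ann. Statist. \textbf{18} (1990)
\bibitem{Kam} Kam, Z.: The reconstruction of structure from electron micrographs of randomly oriented particles. J. Theoret. Biol. \textbf{82} (1980)
\bibitem{KT} Korostelev, A.P., Tsybakov, A.B.: Minimax Theory of Image Reconstruction. Springer (1993)
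\bibitem{NS} Novick, S.J., Stefanski, L.A.: Corrected score estimation via complex variable simulation extrapolation. J. Amer. Statist. Assoc. \textbf{97} (2002)
\bibitem{Pan} Panaretos, V.M.: On random tomography with unobservable projection angles. Ann. Statist. \textbf{37} (2009)
\bibitem{RH} Rosenthal, P.B., Henderson, R.: Optimal determination of particle orientation, absolute hand, and contrast loss in single-particle electron cryomicroscopy. J. Mol. Biol. \textbf{333} (2003)
\bibitem{SKK} Sharon, N., Kileel, J., Khoo, Y., Landa, B., Singer, A.: Method of moments for 3D single particle ab initio modeling with non-uniform distribution of viewing angles. Inverse Problems \textbf{36} (2020)
\bibitem{SW} Singer, A., Wu, H.-T.: Two-dimensional tomography from noisy projections taken at unknown random directions. SIAM J. Imaging Sci. \textbf{6} (2013)
\bibitem{Ste} Stefanski, L.A.: Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. Comm. Statist. Theory Methods \textbf{18} (1989)
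\bibitem{TW} Trefethen, L.N., Weideman, J.A.C.: The exponentially convergent trapezoidal rule. SIAM Rev. \textbf{56} (2014)
\bibitem{Tsy} Tsybakov, A.B.: Introduction to Nonparametric Estimation. Springer (2009)
\end{thebibliography}

\end{document}
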